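\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,mathtools,amsthm,enumitem}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\title{A characterization of the integrability needed for almost everywhere
convergence of Walsh--Kaczmarz series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine exactly how much integrability forces a Walsh--Kaczmarz--Fourier
series to converge almost everywhere. The answer is $L(\log L)^{3/2}$. This
closes the gap between Balashov's divergence examples in
$L(\log L)^{1-\varepsilon}$ (1971) and Young's convergence theorem in
$L(\log L)^2$ (1974). Every integrable function outside $L(\log L)^{3/2}$
has, after a rearrangement of its values and changes of sign, a series that
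diverges almost everywhere. Every Orlicz class not contained in
$L(\log L)^{3/2}$, and in particular $L\log L$, contains a function whose
series diverges everywhere. We also describe all subsequences of
Walsh--Kaczmarz partial sums that converge almost everywhere for every
integrable function.
\end{abstract}

\section{Introduction}\label{s1}

The Walsh--Kaczmarz system is obtained from the Walsh--Paley system by
reversing the binary digits of the index inside each dyadic block
\cite{SWS}. The two orderings behave differently. Shneider \cite{Sh} found
that the Walsh--Kaczmarz--Dirichlet kernels reach the order $\log n$
infinitely often at almost every point, whereas the Paley kernels are bounded
at each point other than the origin. Nevertheless, the analogue of Carleson's
theorem \cite{Ca} holds for both orderings \cite{Bi,Sj,Sc,Yo}, and the
Walsh--Kaczmarz--Fej\'er means of an integrable function converge almost
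everywhere \cite{Gat}.

For each classical system one asks where, between $L_1$ and the spaces $L_p$
with $p>1$, almost everywhere convergence of the partial sums begins; see
\cite{K06}. For trigonometric series, Antonov \cite{An} proved convergence in
$L\log L\log\log\log L$, and a recent preprint \cite{OA} asserts it in
$L\log L$. Gabdullin \cite{Gab}, improving on Konyagin \cite{K00}, proved
divergence in $\varphi(L)$ whenever $\varphi(u)=o(u\sqrt{\log u})$. For
Walsh--Paley series, the analogue of Antonov's theorem is due to Sj\"olin and
Soria \cite{SS}, and the square root example to Bochkarev \cite{Bo}. The
exact class is known for neither system.

For the Kaczmarz ordering the gap is a full power of the logarithm. Balashov
\cite{Ba} constructed almost everywhere divergent series in
$L(\log L)^{1-\varepsilon}$, and Young \cite{Yo} proved convergence in
$L(\log L)^2$. To our knowledge, neither of the exponents $1$ and $2$ has been
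improved since.

\begin{problem}\label{pr}
Find the exact condition on the size of an integrable function under which
its Walsh--Kaczmarz--Fourier series must converge almost everywhere. Is
$L\log L$ sufficient?
\end{problem}

We solve Problem~\ref{pr}. The exact condition is
\[
 \int_0^1|f|\log^{3/2}(2+|f|)\,d\lambda<\infty,
\]
so neither of the earlier exponents is sharp, and $L\log L$ is not
sufficient. The condition is optimal among all conditions on the distribution
of $|f|$ (Theorem~\ref{t1}). In Orlicz classes where it fails, divergence
occurs at every point (Theorem~\ref{t2}). These results do not decide the
trigonometric or the Walsh--Paley problem.

The starting point is the recent work of Weisz, Xie and Yang \cite{WXY}, who
solved Konyagin's problem \cite[Problem~3.3]{K06} on subsequences of
Walsh--Paley partial sums. They measure a set of indices by the dimension over
$\mathbb F_2$ of its quotients $\lfloor n/2^k\rfloor$. From independent
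quotients $q_t$ they build the product $\prod_t(1+w_{2^kq_t}p_t)$, which has
norm one in $L_1$ and stores many bounded functions $p_t$ at once
\cite[Lemma~5.3]{WXY}.

We use this idea in both directions. For divergence, we store about $d$ random
walks in a product of height $2^{O(d)}$. Two further groups of factors amplify
one of the walks by about $d$, and allow the index to select those of its
steps that have the same sign, which gains another $\sqrt d$. For convergence,
we form the product from the large local Fourier coefficients of the given
function. This bounds the dimension of their quotients at all scales together.

The same products answer Konyagin's question for the Kaczmarz ordering. The
admissible sequences are those at bounded distance from numbers $2^sq$ with
bounded $q$ (Theorem~\ref{t4}).

Section~\ref{s2} contains the identities and inequalities that we need.
Section~\ref{s3} states the results and two quantitative estimates. These
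estimates are proved in Sections~\ref{s4} and~\ref{s5}. The divergent series
are constructed in Section~\ref{s6}, and subsequences are treated in
Section~\ref{s7}.

Throughout, $\mathbb N=\{1,2,\ldots\}$ and $\mathbb Z_+=\mathbb N\cup\{0\}$.
Functions are real-valued and defined on $[0,1)$, the Lebesgue measure is
$\lambda$, and $\|\cdot\|_p$ is the norm of $L_p[0,1)$. The logarithm is
natural unless a base is shown. Constants implied by $\lesssim$ and $\gtrsim$
are absolute. We put
\[
 \Phi(u)\coloneqq u\log^{3/2}(2+u)\qquad(u\geq0).
\]

\section{Preliminaries}\label{s2}

This section expresses both kinds of partial sums through conditional
expectations and records an exponential inequality for dyadic martingales.

\subsection{The two orderings}

Write $x=\sum_{l\geq0}x_l2^{-l-1}$, with the terminating expansion for dyadic
rationals, and $n=\sum_{l\geq0}n_l2^l$ for $n\in\mathbb Z_+$. Digitwise
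addition modulo two, denoted by $\oplus$, makes $\mathbb Z_+$ a vector space
over $\mathbb F_2$. The \emph{Rademacher} and \emph{Walsh--Paley functions}
are $r_l(x)\coloneqq(-1)^{x_l}$ and $w_n\coloneqq\prod_lr_l^{n_l}$, so that
$w_mw_n=w_{m\oplus n}$. The \emph{Walsh--Kaczmarz functions} are
$\kappa_0\coloneqq1$ and
\[
 \kappa_n\coloneqq w_{n^\flat},\qquad
 n^\flat\coloneqq2^k+\sum_{i=0}^{k-1}n_i2^{k-1-i}\qquad(2^k\leq n<2^{k+1}).
\]
The map $n\mapsto n^\flat$ permutes each block $[2^k,2^{k+1})$. We write
\[
 s_nf\coloneqq\sum_{m<n}\langle f,w_m\rangle w_m,\qquad
 S_nf\coloneqq\sum_{m<n}\langle f,\kappa_m\rangle\kappa_m,
\]
and $s_*f\coloneqq\sup_n|s_nf|$, $S_*f\coloneqq\sup_n|S_nf|$. For
$F\subset\mathbb N$, let $S_*^Ff\coloneqq\sup_{n\in F}|S_nf|$.

For $0\leq a\leq k$, let $E_{a,k}$ be the conditional expectation given the
digits $x_a,\ldots,x_{k-1}$. It keeps those $w_n$ for which all nonzero digits
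of $n$ lie in $[a,k)$, and annihilates the others. Put
$E_k\coloneqq E_{0,k}$. Then $S_{2^k}=s_{2^k}=E_k$, and $E_kf\to f$ almost
everywhere. The dyadic interval of length $2^{-k}$ containing $x$ is denoted
by $I_k(x)$. The maximal operator $Mf\coloneqq\sup_kE_k|f|$ is bounded on
$L_2$ and satisfies
\begin{equation}\label{weak}
 \varrho\,\lambda\{Mf>\varrho\}\leq\|f\|_1\qquad(\varrho>0).
\end{equation}

The identities in the next lemma are forms of classical kernel formulas
\cite{SWS,Sk}. The reduction of the Kaczmarz ordering to an $L_1$ estimate for
the Paley ordering goes back to Young \cite{Yo}.

\begin{lemma}\label{l21}
Let $f\in L_1[0,1)$, $2^k\leq n<2^{k+1}$ and $\xi=n^\flat$. Then
\begin{align}
 s_nf&=w_n\sum_{l\geq0}n_l(E_{l+1}-E_l)(fw_n),\label{paley}\\
 S_nf&=E_kf+w_\xi\sum_{a=0}^{k-1}\xi_a(E_{a,k}-E_{a+1,k})(fw_\xi).\label{kacz}
\end{align}
If $f=E_Kf$ and $\iota$ reverses the order of the first $K$ digits, then
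\begin{equation}\label{transfer}
 S_*f\leq Mf+2M\bigl(s_*(f\circ\iota)\circ\iota\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We have $n\oplus\zeta<n$ exactly when $\zeta\neq0$ and the highest nonzero
digit of $\zeta$ has a position $l$ with $n_l=1$. Since
$\langle f,w_{n\oplus\zeta}\rangle=\langle fw_n,w_\zeta\rangle$, this gives
\eqref{paley}. In the same way, the functions $\kappa_m$ with $2^k\leq m<n$
are the $w_{\xi\oplus\zeta}$ for which $0<\zeta<2^k$ and the \emph{lowest}
nonzero digit of $\zeta$ has a position $a$ with $\xi_a=1$. This gives
\eqref{kacz}.

Let $\iota$ act also on the digits of the integers $\eta<2^K$, so that
$w_\eta\circ\iota=w_{\iota(\eta)}$. For $k<K$, the description above selects
the $\eta\in[2^k,2^{k+1})$ with $\iota(\eta)<\iota(\xi)$. Hence
\[
 S_nf=E_kf+(E_{k+1}-E_k)\bigl(s_{\iota(\xi)}(f\circ\iota)\circ\iota\bigr).
\]
For $k\geq K$ we have $S_nf=f$. This proves \eqref{transfer}.
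\end{proof}

The theorem of Billard \cite{Bi} and Sj\"olin \cite{Sj} states that
$\|s_*f\|_2\lesssim\|f\|_2$. The map $\iota$ preserves measure, and
$\max_{n\leq2^K}|S_nf|=S_*(E_Kf)$. Therefore, by \eqref{transfer},
\begin{equation}\label{L2}
 \|s_*f\|_2+\|S_*f\|_2\lesssim\|f\|_2\qquad(f\in L_2[0,1)).
\end{equation}

\subsection{An exponential inequality}

The following estimate is standard; compare \cite{CWW}.

\begin{lemma}\label{l22}
Let $I$ be a dyadic interval of length $2^{-k}$. For $i\geq k$, let $g_i$
depend only on the first $i$ digits, and put
\[
 Z_l\coloneqq\sum_{i=k}^{l-1}g_ir_i,\qquad
 [Z]_l\coloneqq\sum_{i=k}^{l-1}g_i^2.
\]
Let $t>0$. Then, on $I$ outside a set of measure $\lesssim e^{-t}\lambda(I)$,
\begin{equation}\label{exp}
 |Z_l|\leq\frac\theta2[Z]_l+\frac{t+|\log_2\theta|}{\theta}
 \qquad\text{for all }l\geq k\text{ and }\theta\in\{2^m:m\in\mathbb Z\}.
\end{equation}
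\end{lemma}

\begin{proof}
Since $\cosh u\leq e^{u^2/2}$, the two sequences
$\exp(\pm\theta Z_l-\theta^2[Z]_l/2)$ are positive supermartingales on $I$
that start at $1$. For $\theta=2^m$, the supremum of each exceeds $e^{t+|m|}$
on a set of measure at most $e^{-t-|m|}\lambda(I)$. Now sum over $m$.
\end{proof}

\section{The main results}\label{s3}

Here we state the criterion, the two estimates on which it rests, and the
result on subsequences.

\subsection{The criterion}

\begin{theorem}\label{t1}
For a nonnegative $\psi\in L_1[0,1)$, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $S_nf\to f$ almost everywhere for every $f$ such that $|f|$ has the same
distribution as $\psi$;
\item $\int_0^1\psi\log^{3/2}(2+\psi)\,d\lambda<\infty$.
\end{enumerate}
If \textup{(ii)} fails, then $S_*f=\infty$ almost everywhere for some such $f$.
\end{theorem}

Thus $L(\log L)^{3/2}$ contains every rearrangement invariant space in which
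all Walsh--Kaczmarz series converge almost everywhere. For Orlicz classes the
divergence can be made to hold at every point. Let $\varphi(L)$ be the set of
$f\in L_1[0,1)$ with $\int_0^1\varphi(|f|)\,d\lambda<\infty$.

\begin{theorem}\label{t2}
Let $\varphi\colon[0,\infty)\to[0,\infty)$ be such that $\varphi(0)=0$ and
$\varphi(u)/u$ is nondecreasing. If
\begin{equation}\label{liminf}
 \liminf_{u\to\infty}\frac{\varphi(u)}{u\log^{3/2}u}>0,
\end{equation}
then $S_nf\to f$ almost everywhere for every $f\in\varphi(L)$. Otherwise there
is $f\in\varphi(L)$ with $S_*f(x)=\infty$ for every $x\in[0,1)$.
\end{theorem}

\subsection{The two estimates}

\begin{theorem}\label{t3}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For all $f\in L_1[0,1)$ and $\varrho>0$,
\[
 \varrho\,\lambda\{S_*f>\varrho\}\lesssim1+\int_0^1\Phi(|f|)\,d\lambda.
\]
\item Let $d,h,H\in\mathbb N$ with $2h\leq d\leq H^2$, and let
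$K\in\mathbb Z_+$. There are a function $P$ and a set $W$, both depending on
finitely many of the digits $x_l$ with $l\geq K$, such that
$0\leq P\leq2^{4d}$, $\|P\|_1=1$, and
\[
 S_*P\geq\frac{2^{h-1}d}{H}\quad\text{on }W,\qquad
 \lambda(W)\geq\Bigl(1-\frac d{H^2}\Bigr)\frac{d}{d+2^{h+2}}.
\]
\end{enumerate}
\end{theorem}

With $2^h$ comparable to $d$ and $H=\lceil2\sqrt d\,\rceil$, part (ii) gives
$S_*P\gtrsim d^{3/2}$ on a set of measure $\gtrsim1$. This matches part (i).

\begin{proof}[Proof of convergence in Theorems~\ref{t1} and~\ref{t2}]
In both cases $\Phi(|f|)$ is integrable. Given $A>0$, choose $U$ so large that
$g\coloneqq f\mathbf 1_{\{|f|>U\}}$ satisfies
$\int\Phi(A|g|)\,d\lambda\leq1$. By \eqref{L2} and the density of Walsh
polynomials, $S_n(f-g)\to f-g$ almost everywhere. Hence, almost everywhere,
\[
 \limsup_{n\to\infty}|S_nf-f|\leq S_*g+|g|\leq2S_*g.
\]
Theorem~\ref{t3}\,(i), applied to $Ag$, gives
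$\lambda\{S_*g>\varrho\}\lesssim1/(A\varrho)$. Let $A\to\infty$.
\end{proof}

The divergence statements are deduced from Theorem~\ref{t3}\,(ii) in
Section~\ref{s6}.

\subsection{Subsequences}

\begin{theorem}\label{t4}
For positive integers $\nu_1<\nu_2<\cdots$, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $S_{\nu_j}f\to f$ almost everywhere for every $f\in L_1[0,1)$;
\item there is $L\in\mathbb N$ such that every $\nu_j$ satisfies
$|\nu_j-2^sq|\leq L$ for some $s\in\mathbb Z_+$ and $q\in\{1,\ldots,L\}$.
\end{enumerate}
If \textup{(ii)} fails, then some $f\in L_1[0,1)$ satisfies
$\sup_j|S_{\nu_j}f(x)|=\infty$ for every $x$.
\end{theorem}

\section{The sufficient estimate}\label{s4}

This section proves Theorem~\ref{t3}\,(i). By \eqref{transfer}, we need an
$L_1$ bound for $s_*$. Sj\"olin's estimate \cite{Sj}, on which Young's theorem
rests, gives the next proposition with $d^2$ in place of $d^{3/2}$.

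\begin{proposition}\label{p41}
Let $d,K\in\mathbb N$, $f=E_Kf$ and $1\leq f\leq2^d$. Then
$\|s_*f\|_1\lesssim d^{3/2}\|f\|_1$.
\end{proposition}

Fix such an $f$. Since $s_nf=f$ for $n\geq2^K$, all indices $n$ in the proof
are taken below $2^K$. For $0\leq l\leq K$, put
\[
 f_l\coloneqq E_lf,\qquad X_l^n\coloneqq E_l(fw_n),\qquad
 \pi_ln\coloneqq2^l\lfloor n/2^l\rfloor.
\]
The map $\pi_l$ is linear over $\mathbb F_2$. We have $|X_l^n|\leq f_l\leq Mf$
and
\begin{gather}
 X_{l+1}^n-X_l^n=r_lX_l^{n\oplus2^l}\qquad(l<K),\label{incr}\\
 X_i^n=w_{n\oplus n'}X_i^{n'}\qquad
 \text{if }\pi_ln=\pi_ln'\text{ and }i\geq l.\label{same}
\end{gather}
Integrating \eqref{weak} over $1\leq\varrho\leq2^d$ gives
\begin{equation}\label{ML1}
 \|Mf\|_1\lesssim d\|f\|_1.
\end{equation}
Let $\mu$ be the probability measure $f\,d\lambda/\|f\|_1$. If $g$ depends
only on the first $l$ digits, then
\begin{equation}\label{mu}
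 \int gf_l\,d\lambda=\|f\|_1\int g\,d\mu.
\end{equation}

\subsection{The dimension of the large quotients}

For $0<\delta\leq1$, define
\begin{align*}
 V_l^\delta(x)&\coloneqq\operatorname{span}_{\mathbb F_2}
 \{\pi_ln:\ |X_i^n(x)|>\delta f_i(x)\text{ for some }i\leq l\},\\
 \Lambda^\delta(x)&\coloneqq\{l<K:\ 2^l\in V_l^\delta(x)\}.
\end{align*}
The space $V_l^\delta(x)$ depends only on the first $l$ digits of $x$. The
next lemma is a martingale version of Chang's bound \cite{Ch} for the
dimension of a large spectrum. Its proof uses the product of
\cite[Lemma~5.3]{WXY}, with new factors added at every scale.

\begin{lemma}\label{l42}
We have $\int\#\Lambda^\delta\,d\mu\leq4d/\delta^2$.
\end{lemma}

\begin{proof}
We omit the superscript $\delta$. Put $U_0\coloneqq\{0\}$ and
$U_l\coloneqq\pi_lV_{l-1}$. By \eqref{same}, $V_l$ is spanned by $U_l$ and the
multiples $n$ of $2^l$ with $|X_l^n|>\delta f_l$. On each dyadic interval of
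length $2^{-l}$, choose among these multiples a basis $B_l$ of $V_l$ modulo
$U_l$. The kernel of $\pi_{l+1}$ on the multiples of $2^l$ is $\{0,2^l\}$, so
\[
 \dim U_{l+1}=\dim U_l+\#B_l-\mathbf 1_{\{l\in\Lambda\}}.
\]
Since $U_K=\{0\}$, we get $\#\Lambda=\sum_{l<K}\#B_l$.

Let $R_{-1}\coloneqq1$ and
\[
 R_l\coloneqq R_{l-1}\prod_{n\in B_l}
 \Bigl(1+\frac\delta2\operatorname{sgn}(X_l^n)\,w_n\Bigr).
\]
On a dyadic interval $I$ of length $2^{-l}$, the function $R_{l-1}$ is a
linear combination of the $w_u$ with $u\in U_l$. Adding a nonempty sum of
distinct elements of $B_l$ to such a $u$ gives a nonzero multiple of $2^l$,
whose Walsh function has integral zero over $I$. Hence
$\int_IR_l\,d\lambda=\int_IR_{l-1}\,d\lambda$, and $R\coloneqq R_{K-1}>0$
satisfies $\int R\,d\lambda=1$.

The $\mu$-average of $w_n$ over $I$ is $X_l^n/f_l$, and $\log(1+u)\geq u-u^2$
for $|u|\leq1/2$. Together with Jensen's inequality, this gives
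\[
 \frac{\delta^2}4\int\sum_{l<K}\#B_l\,d\mu\leq\int\log R\,d\mu
 \leq\log\int R\,d\mu\leq\log2^d\leq d.\qedhere
\]
\end{proof}

From now on, $\delta_0$ is the power of two in $(d^{-1/2}/2,d^{-1/2}]$, and we
write $V_l\coloneqq V_l^{\delta_0}$ and $\Lambda\coloneqq\Lambda^{\delta_0}$.
The increments \eqref{incr} with $l\in\Lambda$ can be summed in absolute
value.

\begin{lemma}\label{l43}
The function $\Gamma\coloneqq\max_n\sum_{l\in\Lambda}|X_l^{n\oplus2^l}|$
satisfies $\|\Gamma\|_1\lesssim d^{3/2}\|f\|_1$.
\end{lemma}

\begin{proof}
Fix $x$ and $n$, and put $y_l\coloneqq|X_l^{n\oplus2^l}|/f_l\in[0,1]$. Suppose
that $y_i>\delta$ and $y_l>\delta$, where $i<l$. Then $V_l^\delta$ contains
both $\pi_l(n\oplus2^i)=\pi_ln$ and $\pi_ln\oplus2^l$, so
$l\in\Lambda^\delta$. Thus all but at most one of the $l$ with $y_l>\delta$
lie in $\Lambda^\delta$. Splitting according to whether $y_l\leq\delta_0$ or
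$\delta<y_l\leq2\delta$, we obtain
\[
 \Gamma\leq\delta_0\sum_{l\in\Lambda}f_l
 +\sum_\delta2\delta\Bigl(Mf+\sum_{l\in\Lambda^\delta}f_l\Bigr),
\]
where $\delta$ runs over the powers of two in $[\delta_0,1]$. By \eqref{ML1},
\eqref{mu} and Lemma~\ref{l42}, the integral of the right-hand side is
$\lesssim\sum_\delta(d/\delta)\|f\|_1\lesssim d^{3/2}\|f\|_1$.
\end{proof}

\subsection{The remaining increments}

For $l<K$, put $\gamma_l\coloneqq0$ if $l\in\Lambda$, and otherwise
\[
 \gamma_l\coloneqq\max_{n\in V_l}|X_l^{n\oplus2^l}|/f_l.
\]
We bound these quantities by relative entropy, in the spirit of \cite{IMR}.
For probability measures on a finite set, $D(p\|q)=\sum p\log(p/q)$. We use
the chain rule, the fact that $D$ does not increase under maps, and Pinsker's
inequality $(\sum|p-q|)^2\leq2D(p\|q)$; see \cite{CT}.

\begin{lemma}\label{l44}
We have $\int\sum_{l<K}\gamma_l^2\,d\mu\leq2d$.
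\end{lemma}

\begin{proof}
Let $\mu_I$ and $\lambda_I$ be the normalized restrictions of $\mu$ and
$\lambda$ to a dyadic interval $I$. For a set $V$ of indices, let $D_I(V)$ be
the relative entropy of the joint law of $(w_n)_{n\in V}$ under $\mu_I$ with
respect to its law under $\lambda_I$. With $I=I_l(x)$, put
\[
 \alpha_l\coloneqq D_I(V_l),\qquad
 \beta_l\coloneqq D_I(V_l\cup\{2^l\}),\qquad
 \eta_l\coloneqq D_I(\{2^l\}).
\]
Conditioning first on $r_l$, the chain rule gives
\[
 \beta_l=\eta_l+\sum_{I'}\mu_I(I')D_{I'}(V_l),
\]
where $I'$ runs over the two halves of $I$. On $I'$ we have
$w_n=\pm w_{\pi_{l+1}n}$ with a constant sign, and
$\pi_{l+1}V_l\subset V_{l+1}$. Hence $D_{I'}(V_l)\leq\alpha_{l+1}$ on $I'$.
Since $\alpha_K=0\leq\alpha_0$, summation yields
\begin{equation}\label{ent}
 \sum_{l<K}\int(\beta_l-\alpha_l)\,d\mu\leq\sum_{l<K}\int\eta_l\,d\mu
 =\int\log\frac f{\|f\|_1}\,d\mu\leq d.
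\end{equation}
The equality is the chain rule for $(r_0,\ldots,r_{K-1})$.

We always have $\beta_l\geq\alpha_l$. Suppose that $l\notin\Lambda$, and let
$T\coloneqq(w_n)_{n\in V_l}$. Every function of $T$ is a linear combination of
the $w_n$ with $n\in V_l$, and $\int_Iw_nr_l\,d\lambda=0$ for these $n$. So,
under $\lambda_I$, the sign $r_l$ is uniform and independent of $T$.

Now condition first on $T$. This shows that $\beta_l-\alpha_l=D(p\|q)$, where
$p$ is the $\mu_I$-law of $(T,r_l)$ and $q$ is the product of the $\mu_I$-law
of $T$ with the uniform law on $\{\pm1\}$. For $n\in V_l$, the function
$w_nr_l$ has mean $X_l^{n\oplus2^l}/f_l$ under $p$ and mean zero under $q$.
Pinsker's inequality gives $\gamma_l^2\leq2(\beta_l-\alpha_l)$, and
\eqref{ent} completes the proof.
\end{proof}

\subsection{The maximal estimate}

To pass to the maximum over $n$, we select maximal tiles, as in the usual
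proofs of the Walsh--Carleson theorem \cite{Bi,Sj,Th}.

\begin{proof}[Proof of Proposition~\ref{p41}]
\emph{Step 1: the exceptional set.}
A \emph{tile} is a pair $(I,n)$, where $I$ is a dyadic interval of length
$2^{-l}\geq2^{-K}$ and $n<2^K$ is a multiple of $2^l$. Its \emph{coefficient}
is the value of $|X_l^n|$ on $I$. A tile $(I',n')$ with $\lambda(I')=2^{-l'}$
lies \emph{below} $(I,n)$ if $I'\subset I$ and $n'=\pi_{l'}n$. This is a
partial order, and the functions $\mathbf 1_Iw_n$ of incomparable tiles are
orthogonal.

For $j\in\mathbb Z_+$, let $a_j\coloneqq2^{d-j}$, and let $\mathcal T_j$ be
the set of maximal tiles among those with coefficient greater than $a_j$.
Bessel's inequality gives
\[
 \sum_{(I,n)\in\mathcal T_j}\lambda(I)\leq a_j^{-2}\|f\|_2^2\leq4^j.
\]
For $(I,n')\in\mathcal T_j$ with $\lambda(I)=2^{-k}$, write
$\Delta_i\coloneqq X_{i+1}^{n'}-X_i^{n'}$, and consider on $I$ the martingales
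\[
 Z_l\coloneqq\sum_{i=k}^{l-1}n'_i\Delta_i,\qquad
 Z'_l\coloneqq\sum_{i=k}^{l-1}\mathbf 1_{\{i\notin\Lambda\}}n'_i\Delta_i,\qquad
 N_l\coloneqq\sum_{i=k}^{l-1}X_i^{n'}\Delta_i.
\]
By \eqref{incr}, Lemma~\ref{l22} applies to each of them. We use it with
$t=2(d+j)$, and let $\Omega$ be the union of all the exceptional sets. Then
\[
 \lambda(\Omega)\lesssim\sum_{j\geq0}4^je^{-2(d+j)}\lesssim4^{-d},
\]
and by \eqref{L2},
\begin{equation}\label{Omega}
 \int_\Omega s_*f\,d\lambda\lesssim2^{-d}\|f\|_2\leq1\leq\|f\|_1.
\end{equation}

\emph{Step 2: the decomposition.}
Fix $x\notin\Omega$ and $n<2^K$. All functions are now evaluated at $x$. Put
$\sigma_{-1}\coloneqq0$ and
\[
 \sigma_l\coloneqq\sum_{i<l}n_i(X_{i+1}^n-X_i^n)\qquad(0\leq l\leq K).
\]
By \eqref{paley}, $|s_nf|=|\sigma_K|$.

The tiles $\mathbf p_l\coloneqq(I_l(x),\pi_ln)$ form a descending chain. Let
$\tau_j$ be the least $l$ for which $\mathbf p_l$ lies below a member of
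$\mathcal T_j$, with $\tau_j\coloneqq K+1$ if there is none. Then
$\tau_{j+1}\leq\tau_j$, and
\begin{equation}\label{above}
 \text{for }l<\tau_j,\text{ every tile above or equal to }\mathbf p_l
 \text{ has coefficient at most }a_j.
\end{equation}
If $\tau_j\leq K$, choose $(I,n')\in\mathcal T_j$ above $\mathbf p_{\tau_j}$,
and use the notation of Step~1 for this tile. Then $x\in I$, $k\leq\tau_j$ and
$\pi_{\tau_j}n=\pi_{\tau_j}n'$. By \eqref{same},
\begin{equation}\label{replace}
 |\sigma_l-\sigma_{\tau_j}|=|Z_l-Z_{\tau_j}|\qquad(\tau_j\leq l\leq K).
\end{equation}
Finally, choose $J$ with $a_J/2<\delta_0Mf\leq a_J$. Since
$2^{-d}\leq\delta_0Mf\leq2^d$, we have $0\leq J\leq2d$.

\emph{Step 3: small coefficients.}
Let $j>J$ with $\tau_j<\tau_{j-1}$, and put $a\coloneqq a_{j-1}$. For
$k\leq l<\tau_{j-1}$, the tile $(I_l(x),\pi_ln')$ lies above
$\mathbf p_{\tau_{j-1}-1}$. Hence $|X_l^{n'}|\leq a$ by \eqref{above}. For
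such $l$, the sum $q_l\coloneqq\sum_{i=k}^{l-1}\Delta_i^2$ satisfies
\[
 q_l=(X_l^{n'})^2-(X_k^{n'})^2-2N_l,\qquad
 [N]_l\leq a^2q_l,\qquad[Z]_l\leq q_l.
\]
Inequality \eqref{exp} for $N$, with $\theta=1/(2a^2)$, gives
$2|N_l|\leq q_l/2+C(d+j)a^2$. Therefore $q_l\lesssim(d+j)a^2$. Inequality
\eqref{exp} for $Z$, with $\theta=1/a$, now gives $|Z_l|\lesssim(d+j)a$. Also
$|\sigma_{\tau_j}-\sigma_{\tau_j-1}|\leq2a$ by \eqref{above}. With
\eqref{replace}, we conclude that
\[
 |\sigma_{\tau_{j-1}-1}-\sigma_{\tau_j-1}|\lesssim(d+j)a_j.
\]
This bound is trivial when $\tau_j=\tau_{j-1}$.

For large $j$, the number $\tau_j$ has a constant value $\tau$. By
\eqref{above}, $X_l^n=0$ for $l<\tau$, so $\sigma_{\tau-1}=0$. Summing over
$j>J$, we get
\begin{equation}\label{small}
 |\sigma_{\tau_J-1}|\lesssim d\,a_J\lesssim\sqrt d\,Mf.
\end{equation}

\emph{Step 4: large coefficients.}
If $\tau_J=K+1$, then \eqref{small} already bounds $\sigma_K$. Otherwise,
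consider the tile $(I,n')$ chosen for $j=J$. Since
$|X_k^{n'}|>a_J\geq\delta_0f_k$, we have $\pi_ln'\in V_l$ for all $l\geq k$.
So $|\Delta_l|\leq\gamma_lf_l$ whenever $l\geq k$ and $l\notin\Lambda$, and
\[
 [Z']_l\leq Mf\sum_{i<K}f_i\gamma_i^2.
\]
Inequality \eqref{exp} for $Z'$, with $\theta=1/a_J$, gives
\[
 |Z'_l|\lesssim\sqrt d\sum_{i<K}f_i\gamma_i^2+\sqrt d\,Mf.
\]
Moreover, $|Z_l-Z'_l|\leq\Gamma$ and
$|\sigma_{\tau_J}-\sigma_{\tau_J-1}|\leq Mf$. Combining these bounds with
\eqref{replace} and \eqref{small}, we arrive at
\[
 s_*f\lesssim\sqrt d\,Mf+\sqrt d\sum_{i<K}f_i\gamma_i^2+\Gamma
 \qquad\text{outside }\Omega.
\]
Each term has integral $\lesssim d^{3/2}\|f\|_1$: the first by \eqref{ML1},
the second by \eqref{mu} and Lemma~\ref{l44}, and the third by
Lemma~\ref{l43}. Together with \eqref{Omega}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}\,(i)]
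We may assume that $f\geq0$. Write $f=\sum_{d\geq1}f^{(d)}$, where
$f^{(1)}\coloneqq f\mathbf 1_{\{f\leq2\}}$ and
$f^{(d)}\coloneqq f\mathbf 1_{\{2^{d-1}<f\leq2^d\}}$ for $d\geq2$. Fix $K$ and
put $g_d\coloneqq(E_Kf^{(d)})\circ\iota$. Since
$1\leq1+2^dg_d\leq2^{2d+1}$, Proposition~\ref{p41} gives
\[
 \|s_*g_d\|_1\lesssim d^{3/2}\bigl(2^{-d}+\|f^{(d)}\|_1\bigr).
\]
Summing over $d$, we get
$\|s_*((E_Kf)\circ\iota)\|_1\lesssim1+\int\Phi(f)\,d\lambda$. By
\eqref{transfer} and \eqref{weak}, the required bound holds for
$S_*(E_Kf)=\max_{n\leq2^K}|S_nf|$. Let $K\to\infty$.
\end{proof}

\section{The necessary estimate}\label{s5}

This section proves Theorem~\ref{t3}\,(ii). Formula \eqref{kacz} reveals the
digits of $x$ downwards, starting below a position $k$ that we may choose. We
arrange that the choice of $k$ selects a block of digits on which the
conditional expectation of $P$ equals $2^h$. The remaining freedom in $\xi$
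then selects increments inside this block.

\subsection{The product construction}

Give the Rademacher functions $r_K,r_{K+1},\ldots$ the following names, in
order of increasing position:
\[
 B_0,u_0,B_1,u_1,\ldots,B_d,u_d;\qquad c_1,\ldots,c_d;\qquad
 v_0,z_0,v_1,z_1,\ldots,v_d,z_d.
\]
Here $B_i$ stands for a block of $d$ functions $b_{i,d},\ldots,b_{i,1}$. Thus
$b_{i,1}$ lies immediately below $u_i$.

For $1\leq i\leq d$, let $T_i$ be the least $m\leq d$ with
$|b_{i,1}+\cdots+b_{i,m}|=H$, and let $T_i\coloneqq\infty$ if there is none.
Kolmogorov's maximal inequality gives $\lambda\{T_i<\infty\}\leq d/H^2$. The
stopped walk
\[
 p_i\coloneqq\frac1H\sum_{t=1}^{\min(d,T_i)}b_{i,t}
\]
depends only on $B_i$, has mean zero, and satisfies $|p_i|\leq1$. Its
conditional expectation given $b_{i,1},\ldots,b_{i,m}$ is
$H^{-1}\sum_{t\leq\min(m,T_i)}b_{i,t}$.

Put $\chi_t\coloneqq c_t\prod_{i=0}^db_{i,t}$ for $1\leq t\leq d$, and define
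\begin{equation}\label{P}
 P\coloneqq\prod_{t=1}^d(1+\chi_t)\ \prod_{t=0}^d(1+u_tv_t)\
 \prod_{j=h}^d(1+z_jp_{j-h+1}).
\end{equation}
There are at most $4d$ factors, each with values in $[0,2]$. Each has the form
$1+r_lg$, where $g$ depends only on digits below $l$, and the \emph{leading
positions} $l$ are distinct. Averaging over the digits from the top down shows
that
\begin{equation}\label{lead}
 E_kP\text{ is the product of the factors with leading position below }k.
\end{equation}
In particular, $0\leq P\leq2^{4d}$ and $\|P\|_1=1$.

\subsection{The partial sums and the lower estimate}

For $h\leq j\leq d$, let
\[
 A_j\coloneqq\{u_{j-h}\neq v_{j-h}\}\cap\bigcap_{t=j-h+1}^{j}\{u_t=v_t\}.
\]

\begin{lemma}\label{l51}
Let $h\leq j\leq d$, $i=j-h+1$ and $\Theta\subset\{1,\ldots,d\}$. Choose $n$
with $\kappa_n=z_j\prod_{t\in\Theta}\chi_t$. Then
\[
 |S_nP|=\frac{2^h}H\Bigl|\sum_{t\in\Theta}b_{i,t}\Bigr|
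 \qquad\text{on }A_j\cap\{T_i=\infty\}.
\]
\end{lemma}

\begin{proof}
Let $\xi=n^\flat$ and let $k$ be the position of $z_j$, so that
$2^k\leq n<2^{k+1}$. Since $(1+\chi_t)\chi_t=1+\chi_t$, we have $Pw_\xi=Pz_j$.
By \eqref{lead},
\begin{equation}\label{EkP}
 E_k(Pw_\xi)=p_i\,E_kP=p_i\prod_{t=1}^d(1+\chi_t)\prod_{t=0}^j(1+u_tv_t)
 \prod_{j'=h}^{j-1}(1+z_{j'}p_{j'-h+1}).
\end{equation}
Put $Y_a\coloneqq E_{a,k}(Pw_\xi)$, and let $a_0$ be the position of
$u_{i-1}$. We compute $Y_a$ at a point of $A_j\cap\{T_i=\infty\}$.

Suppose first that $a\leq a_0$. The factor $1+u_{i-1}v_{i-1}$ depends only on
digits in $[a,k)$ and vanishes at our point. Hence $Y_a=0$. For the same
reason, $E_kP=0$.

Suppose next that $a_0<a\leq k$. Then $E_{a,k}$ averages over the whole of
$B_0,\ldots,B_{i-1}$. Averaging over $B_0$ removes the first product in
\eqref{EkP}, because $b_{0,t}$ occurs only in $\chi_t$. Averaging over
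$B_1,\ldots,B_{i-1}$ then removes the third product. The remaining factors
depend on disjoint sets of digits, so
\[
 Y_a=E_{a,k}(p_i)\prod_{t=0}^jE_{a,k}(1+u_tv_t).
\]
If $a$ lies above the block $B_i$, then $E_{a,k}(p_i)=0$. If $a$ is the
position of $b_{i,m}$, then the factors with $t<i$ equal $1$, and the $h$
factors with $i\leq t\leq j$ equal $2$. In that case
\[
 Y_a=\frac{2^h}H(b_{i,1}+\cdots+b_{i,m}).
\]

Thus $Y_a-Y_{a+1}$ equals $2^hb_{i,m}/H$ at the position of $b_{i,m}$, and it
vanishes at all positions outside $B_i$, except possibly $a_0$. We have
$\xi_{a_0}=0$, and the digit of $\xi$ at the position of $b_{i,m}$ is $1$
exactly when $m\in\Theta$. The lemma follows from \eqref{kacz}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}\,(ii)]
Let $W$ consist of the points $x\in\bigcup_jA_j$ such that
$T_{j-h+1}(x)=\infty$ for the least $j$ with $x\in A_j$. At such a point, take
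$i=j-h+1$, and let $\Theta$ be the larger of the two sets
$\{t:b_{i,t}(x)=1\}$ and $\{t:b_{i,t}(x)=-1\}$. Lemma~\ref{l51} gives
$S_*P(x)\geq2^{h-1}d/H$.

To estimate $\lambda(W)$, put $N\coloneqq\sum_{j=h}^d\mathbf 1_{A_j}$. Its
mean is
\[
 m\coloneqq(d-h+1)2^{-h-1}\geq d\,2^{-h-2}.
\]
The sets $A_j$ and $A_{j'}$ are disjoint if $0<|j-j'|\leq h$ and independent
if $|j-j'|>h$. Hence $\int N^2\,d\lambda\leq m+m^2$. By the Cauchy--Schwarz
inequality,
\[
 \lambda\{N>0\}\geq\frac m{1+m}\geq\frac d{d+2^{h+2}}.
\]
The stopping times $T_i$ are independent of all the $u_t$ and $v_t$.
Therefore $\lambda(W)\geq(1-d/H^2)\lambda\{N>0\}$.
\end{proof}

\section{Divergence}\label{s6}

We now complete the proofs of Theorems~\ref{t1} and~\ref{t2}.

\subsection{Divergence almost everywhere}

\begin{proof}[Proof of divergence in Theorem~\ref{t1}]
Suppose that $\int\Phi(\psi)\,d\lambda=\infty$. For $i\in\mathbb N$, put
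\[
 d_i\coloneqq4^i,\quad U_i\coloneqq2^{4d_i},\quad
 \psi_i\coloneqq\psi\mathbf 1_{\{U_i<\psi\leq U_{i+1}\}},\quad
 m_i\coloneqq\|\psi_i\|_1.
\]
Then $m_i\to0$ and $\sum_im_id_i^{3/2}=\infty$. The terms with $m_i<d_i^{-2}$
have a finite sum. So there is a set $\mathcal I$ of indices, all of the same
parity, such that
\[
 d_i^{-2}\leq m_i\leq1\quad(i\in\mathcal I),\qquad
 \sum_{i\in\mathcal I}\min(1,m_id_i^{3/2})=\infty.
\]
All indices below belong to $\mathcal I$. Choose $\varrho_i\in[1,d_i]$ tending
to infinity so slowly that $\sum_i\min(1,m_id_i^{3/2})/\varrho_i=\infty$.

Let $h_i$ be the least positive integer with
$m_i2^{h_i-2}\sqrt{d_i}\geq\varrho_i$. Then
\[
 2^{h_i}\leq\max\bigl(2,\,8\varrho_i/(m_i\sqrt{d_i})\bigr)\leq8d_i^{5/2}.
\]
After discarding finitely many indices, we have $2h_i\leq d_i$. Apply
Theorem~\ref{t3}\,(ii) with $d_i$, $h_i$ and $H=2\sqrt{d_i}$, on disjoint
ranges of digits. We obtain functions $P_i$ and independent sets $W_i$ with
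\[
 m_iS_*P_i\geq\varrho_i\quad\text{on }W_i,\qquad
 \lambda(W_i)\gtrsim\min(1,m_id_i^{3/2}/\varrho_i).
\]
By the Borel--Cantelli lemma, almost every point lies in infinitely many
$W_i$.

We next replace $m_iP_i$ by a function with the distribution of $\psi_i$.
Choose $K_i$ with $P_i=E_{K_i}P_i$. On each dyadic interval $I$ of length
$2^{-K_i}$, define $g_i\geq0$ so that the distribution of its nonzero values
is $\int_IP_i\,d\lambda$ times that of $\psi_i$. There is room for this,
because
\[
 \lambda\{\psi_i>0\}\int_IP_i\,d\lambda
 \leq\frac{m_i}{U_i}\,U_i\lambda(I)\leq\lambda(I).
\]
Then $g_i$ has the distribution of $\psi_i$, and $E_{K_i}g_i=m_iP_i$. Hence
$S_*g_i\geq m_iS_*P_i$, and $\sup_iS_*g_i=\infty$ almost everywhere.

To separate the supports, let $g_i'$ equal $g_i$ where all $g_{i'}$ with
$i'>i$ vanish, and zero elsewhere. Since $U_{i+2}=U_{i+1}^4$,
\[
 \|g_i-g_i'\|_2^2\leq U_{i+1}^2\sum_{i'\geq i+2}U_{i'}^{-1}\leq2U_{i+1}^{-2}.
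\]
By \eqref{L2}, $\sum_iS_*(g_i-g_i')$ and each $S_*g_i'$ are finite almost
everywhere. So, for almost every $x$,
\begin{equation}\label{gi}
 S_*g_i'(x)<\infty\ \text{ for all }i,\qquad\sup_iS_*g_i'(x)=\infty.
\end{equation}

The $g_i'$ have disjoint supports. The distribution of the nonzero values of
$\sum_ig_i'$ is dominated, as a measure, by that of $\psi$. We can therefore
define $g_0\geq0$, vanishing on these supports, so that $g_0+\sum_ig_i'$ has
the distribution of $\psi$. For independent uniform signs $\varepsilon_i$, put
\[
 f_\varepsilon\coloneqq g_0+\sum_i\varepsilon_ig_i'.
\]
The series converges in $L_1$, and $|f_\varepsilon|$ has the distribution of
$\psi$.

Fix $x$ satisfying \eqref{gi}. For any $i$ and $n$, conditioning on the other
signs shows that $|S_nf_\varepsilon(x)|\geq|S_ng_i'(x)|$ with probability at
least $1/2$. Hence $S_*f_\varepsilon(x)=\infty$ with probability at least
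$1/2$. By the first part of \eqref{gi}, this event is unaffected by changing
finitely many signs, so its probability is $1$. Fubini's theorem gives a
choice of signs for which $S_*f_\varepsilon=\infty$ almost everywhere.
\end{proof}

\subsection{Divergence everywhere}

We cover each exceptional set by a modulated multiple of its indicator
function. This device is taken from \cite{GO} and \cite[Section~6.2]{WXY}.

\begin{lemma}\label{l61}
Let $F\subset\mathbb N$ be infinite, and let $\varphi$ be nondecreasing with
$\varphi(0)=0$ and $u\leq\varphi(u)<\infty$. Suppose that for all $A\geq1$,
$\varepsilon>0$ and $K\in\mathbb N$ there is a Walsh polynomial $Q$ with
\[
 E_KQ=0,\qquad\int\varphi(A|Q|)\,d\lambda\leq\varepsilon,\qquad
 \lambda\{S_*^FQ\leq A\}\leq\varepsilon.
\]
Then some $f\in\varphi(L)$ satisfies $S_*^Ff(x)=\infty$ for every $x$.
\end{lemma}

\begin{proof}
Start with any $m_1\in F$. Given $m_\ell\in F$, choose $K$ with
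$2^K\geq m_\ell$. Take $Q_\ell$ from the hypothesis, with $A=4^\ell$ and
$\varepsilon=2^{-\ell}/\varphi(16^\ell)$, and put
$Y_\ell\coloneqq\{S_*^FQ_\ell\leq4^\ell\}$. Choose $K'>K$ with
$Q_\ell=E_{K'}Q_\ell$. Then choose $m_\ell',m_{\ell+1}\in F$ and
$k\in\mathbb N$ with
\[
 2^{K'}\leq m_\ell'\leq2^k,\qquad2^{k+1}\leq m_{\ell+1}.
\]
Set $G_\ell\coloneqq4^\ell r_k\mathbf 1_{Y_\ell}$. The set $Y_\ell$ depends
only on the first $K'$ digits. So $Q_\ell$ is a combination of the $\kappa_m$
with $m_\ell\leq m<m_\ell'$, and $G_\ell$ is a combination of those with
$m_\ell'\leq m<m_{\ell+1}$.

By our choice of $\varepsilon$,
\[
 \sum_\ell\int\bigl(\varphi(4^\ell|Q_\ell|)+\varphi(4^\ell|G_\ell|)\bigr)
 \,d\lambda\leq2.
\]
In particular, $f\coloneqq\sum_\ell(Q_\ell+G_\ell)$ converges absolutely in
$L_1$. A convergent series of nonnegative numbers $y_1,y_2,\ldots$ has sum at
most $2^iy_i$ for some $i$. Applying this to
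$|Q_1|,|G_1|,|Q_2|,|G_2|,\ldots$, we see that $f\in\varphi(L)$.

Finally, at every point,
\[
 S_nf-S_{m_\ell}f=S_nQ_\ell\quad(m_\ell\leq n\leq m_\ell'),\qquad
 S_{m_{\ell+1}}f-S_{m_\ell'}f=G_\ell.
\]
The supremum defining $S_*^FQ_\ell$ is attained in $F\cap[m_\ell,m_\ell']$.
Thus the first identity gives $2S_*^Ff\geq4^\ell$ outside $Y_\ell$, and the
second gives the same bound on $Y_\ell$. Let $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of divergence in Theorem~\ref{t2}]
Suppose that \eqref{liminf} fails. It still fails for $\varphi(u)+u$, so we
may assume that $\varphi(u)\geq u$. We verify the hypothesis of
Lemma~\ref{l61} with $F=\mathbb N$.

Given $A$, $\varepsilon$ and $K$, choose $\ell\in\mathbb N$ with
$5\cdot4^{-\ell}\leq\varepsilon$, and put $c\coloneqq8^{-\ell}/2$. For large
$U$, let $d=4^m$ be the largest power of four with $2^{4d}\leq U$. Then
$16d>\log_2U$. Apply Theorem~\ref{t3}\,(ii) with $h=2(m-\ell)$ and
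$H=2^{m+\ell}$. It gives $S_*P\geq cd^{3/2}$ on a set of measure at least
$1-5\cdot4^{-\ell}$.

Put $\alpha\coloneqq2A/(cd^{3/2})$ and $Q\coloneqq\alpha(P-1)$. Then $E_KQ=0$.
For large $U$ we have $\alpha A<1$, and so $S_*Q\geq2A-\alpha>A$ on that set.
Since $A|Q|\leq U$ and $\|Q\|_1\leq2\alpha$,
\[
 \int\varphi(A|Q|)\,d\lambda\leq2\alpha A\,\frac{\varphi(U)}U
 \lesssim\frac{A^2}c\,\frac{\varphi(U)}{U\log^{3/2}U}.
\]
This is at most $\varepsilon$ for suitable arbitrarily large $U$.
\end{proof}

\section{Subsequences of partial sums}\label{s7}

In this section we prove Theorem~\ref{t4}. Put
$F\coloneqq\{\nu_j:j\in\mathbb N\}$.

\subsection{The convergent case}

Assume (ii). The coefficients of an integrable function tend to zero, so it is
enough to consider $n=2^sq\to\infty$ with $q\leq L$. Let $2^k\leq n<2^{k+1}$
and $\xi=n^\flat$. For $a<k$, the digit $\xi_a=n_{k-1-a}$ vanishes unless
$a<k-s\leq L$. Moreover, $|E_k(fw_\xi)|=|E_{k+1}f-E_kf|$. For $k\geq L$,
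formula \eqref{kacz} therefore gives
\[
 |S_nf-E_kf|\leq2\sum_{a=0}^{L}E_{a,k}|E_{k+1}f-E_kf|.
\]
The $a$th term at $x$ is the average of $|E_{k+1}f-E_kf|$ over the $2^a$
points obtained by altering the first $a$ digits of $x$. It tends to zero for
almost every $x$. This proves (i).

\subsection{The divergent case}

Assume that (ii) fails. We claim that, for every $L\in\mathbb N$, there are
$n\in F$ with $2^k\leq n<2^{k+1}$ and a position $a$ such that $\xi=n^\flat$
satisfies
\[
 \xi_a\neq\xi_{a+1},\qquad L\leq a<k-L.
\]
Suppose not. Then for some $L$, every $n\in F$ with $k>2L$ has
$n_{L-1}=\cdots=n_{k-L-1}$. Such an $n$ is within $2^L$ of a number $2^{k-L}q$
with $1\leq q\leq2^{L+1}$, and so (ii) holds. This proves the claim.

Let $h\geq2$ and $d,K\in\mathbb N$. By the claim, we can choose $d$ such
indices, with data $\xi^{(i)}$, $k_i$ and $a_i$, so that $K\leq a_1$ and
$a_i+h<k_i<a_{i+1}$. Put
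\[
 P\coloneqq\prod_{i=1}^d\Bigl((1+w_{\xi^{(i)}})\prod_{b=a_i}^{a_i+h}(1+r_b)\Bigr).
\]
The factors have distinct leading positions. Hence \eqref{lead} holds,
$P\geq0$, and $E_KP=1$.

Fix $i$ and omit it from the notation. Since $Pw_\xi=P$, the functions
$Y_b\coloneqq E_{b,k}(Pw_\xi)$ satisfy
\[
 Y_b=\prod_{l=b}^{a+h}(1+r_l)\qquad(a\leq b\leq k),
\]
where an empty product is $1$. On $\{r_a=-1\}$ we have $E_kP=0$ and $Y_b=0$
for $b\leq a$. On this set, \eqref{kacz} reads
\[
 w_\xi S_nP=\sum_{b=a}^{k-1}\xi_b(Y_b-Y_{b+1}).
\]
Consider the two sets on which $r_a=-1$, $r_{a+2}=\cdots=r_{a+h}=1$, and
$r_{a+1}$ equals $1$ or $-1$, respectively. The sum is constant on each of
them. Only $Y_{a+1}$ differs between the two sets, and it differs by $2^h$.
Its coefficient in the sum is $\xi_{a+1}-\xi_a=\pm1$. So $|S_nP|\geq2^{h-1}$
on at least one of the two sets, and this set has measure $2^{-h-1}$.

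The sets obtained for different $i$ are independent. Therefore
\[
 \lambda\{S_*^FP<2^{h-1}\}\leq(1-2^{-h-1})^d.
\]
Given $A$ and $\varepsilon$, put $Q\coloneqq\varepsilon(P-1)/(2A)$, and choose
first $h$ and then $d$ large. Then $Q$ satisfies the hypothesis of
Lemma~\ref{l61} with $\varphi(u)=u$. This completes the proof of
Theorem~\ref{t4}.\qed

\medskip
For example, the sequence $\nu_j=4^j+2^j$ has bounded binary variation, so the
Walsh--Paley sums $s_{\nu_j}f$ converge almost everywhere for every integrable
$f$ \cite[Corollary~7.2]{WXY}. This sequence fails condition (ii). Hence the
Walsh--Kaczmarz sums $S_{\nu_j}f$ of some integrable function are unbounded at
every point.

\end{document}
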